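\documentclass[a4paper]{scrartcl}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\newlist{hypothenum}{enumerate}{1}
\setlist[hypothenum,1]{label=(\roman*)}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\co}{\mathfrak{co}}
\newcommand{\model}{\mathcal{X}}
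\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Sb}{\overline{S}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\defi}{def}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title{Completeness of closed manifolds modelled on $\SO(n,1)$ or on its Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $n \geq 3$, we prove that every closed manifold locally modelled on the group $\SO^+(n,1)$ or on its Lie algebra is complete. The case $n = 3$ settles the completeness problem for compact holomorphic Riemannian threefolds of constant curvature.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

A manifold that is locally modelled on a homogeneous space~$\model$ has a developing map, from its universal cover to~$\model$. It is called \emph{complete} when this map is a covering. If $\model$~has an invariant Riemannian metric, all closed manifolds modelled on it are complete. Very little is known otherwise. Markus conjectured that closed affine manifolds with a parallel volume form are complete, and the same question is open for reductive homogeneous spaces (see the introduction of~\cite{KT24}). The two landmark results concern Lorentzian manifolds: Carri\`ere~\cite{Car89} treated the flat ones, and Klingler~\cite{Kli96} those of constant curvature.

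Complexifying three-dimensional Lorentzian geometry gives two models of \emph{holomorphic Riemannian} metrics of constant curvature: the space~$\C^3$, and the group~$\SL_2(\C)$ with its Killing form. Ghys~\cite{Ghy95} used the second one to construct deformations of the compact homogeneous spaces of~$\SL_2(\C)$. Dumitrescu and Zeghib~\cite{DZ09} then proved that every compact complex threefold with a holomorphic Riemannian metric has a finite cover that carries one of constant curvature. To turn this into a uniformization theorem, one needs to know that these structures are complete. This problem was left open for both models.

The closest earlier result is due to Tholozan~\cite{Tho15}. He proved completeness for closed manifolds modelled on a simple Lie group of real rank one, and on certain flat spaces, under the assumption that the developing map is injective. It is also known that complete structures modelled on~$\SO^+(n,1)$ remain complete when they are deformed \cite{GK17, Tho15}. The recent progress of Diaf, Galiay and Hanounah on Markus's conjecture \cite{DGH26a, DGH26b} again concerns quotients of open subsets of the model.

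In this paper we prove completeness for both holomorphic Riemannian models, with no assumption on the developing map or on the holonomy. Since $\PSL_2(\C) \simeq \SO^+(3,1)$, each model is the first member of an infinite family, and we treat these families as well.

\subsection{Basic notations}

We fix $n \geq 3$, and we set $m := n-1$ and $G := \SO^+(n,1)$.
\begin{itemize}
\item The group~$G$ acts on the upper half-space $\Hyp^n = \R^m \times \R_{>0}$ and on its boundary $\Sph^m = \R^m \cup \{\infty\}$.
\item We view the elements of its Lie algebra~$\g$ as the vector fields
\[X(w) = b + Aw + q_c(w), \qquad q_c(w) := 2\langle c, w \rangle w - |w|^2 c\]
on~$\R^m$, where $b, c \in \R^m$ and $A \in \co(m) := \R \Id \oplus \mathfrak{so}(m)$. For $w \neq 0$, both maps $A \mapsto Aw$ and $c \mapsto q_c(w)$ are onto~$\R^m$.
\item We fix a $G$-equivariant family $(\|\cdot\|_p)_{p \in \Hyp^n}$ of Euclidean norms on~$\g$, and we write $\|X\| := \|X\|_{(0,1)}$.
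\end{itemize}
We consider two models, distinguished by a parameter $\kappa \in \{0, 1\}$.
\begin{itemize}
\item The \emph{curved model} ($\kappa = 1$) is $\model = G$, on which $G \times G$ acts by left and right translations. For $X \in \g$, $y \in \model$ and $w \in \R^m$, we set
\[e^X \cdot y := \exp(X)\,y, \qquad e^X \cdot w := \exp(X)(w).\]
\item The \emph{flat model} ($\kappa = 0$) is $\model = \g$, on which $G \ltimes \g$ acts affinely. We set
\[e^X \cdot y := y + X, \qquad e^X \cdot w := w + X(w).\]
\end{itemize}
For a constant vector field~$b$, we write $\tau_b$ instead of~$e^b$.

The symbols $\lesssim$, $\asymp$ and~$O(\cdot)$ hide constants that may depend on the closed manifold under study. Dependence on other parameters is shown by a subscript or stated in the text.

\subsection{Statement of main result}

\begin{mainthm}
Let $n \geq 3$ and $G = \SO^+(n,1)$. Let $M$ be a closed connected manifold locally modelled on $(G \times G,\, G)$ or on $(G \ltimes \g,\, \g)$. Then $M$~is complete.
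\end{mainthm}

The flat case is an instance of Markus's conjecture, for metrics of signature $\big(n, \frac{n(n-1)}{2}\big)$. For $n = 2$, the two statements are special cases of the theorems of Klingler and Carri\`ere.

\begin{corollary}
Let $M$ be a compact connected complex threefold with a holomorphic Riemannian metric.
\begin{hypothenum}
\item If the metric has constant curvature, it is geodesically complete.
\item In all cases, the universal cover of~$M$ is biholomorphic to $\C^3$ or to~$\SL_2(\C)$.
\end{hypothenum}
\end{corollary}
\begin{proof}
In case~(i), up to scaling, $M$~is locally isometric to $\C^3 \simeq \mathfrak{sl}_2(\C)$ or to~$\SL_2(\C)$. The isometry groups of these spaces have finitely many components. So the Main Theorem with $n = 3$ applies to a finite cover of~$M$, and the universal cover of~$M$ is the whole space. Point~(ii) follows from~(i) and from the theorem of Dumitrescu and Zeghib quoted above.
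\end{proof}

\subsection{Strategy of the proof}

Our basic estimate resembles the mechanism behind Smilga's construction of proper affine actions~\cite{Smi18}. He describes a strongly contracting affine map~$g$ by its noncontracting affine subspace and by a small number~$s(g)$. Multiplying $g$ by a further factor in general position moves this subspace only by~$O(s(g))$, and the error made in the neutral directions stays bounded however strong the contraction is (\cite{Smi18}, Propositions 7.4 and~8.1).

Our estimate is infinitesimal, and applies along paths rather than along words. In the flat model, the noncontracting subspaces are the translates of the parabolic subalgebras of~$\g$; in the curved model, they become cosets of parabolic subgroups. To every point of the universal cover of~$M$ we attach such a subspace, and a number~$h$ that plays the role of~$s(g)$. Moving along the subspace has a bounded cost even when $h$~is tiny, and changes the subspace only by~$O(h)$. We prove this directly, so no statement from~\cite{Smi18} is needed.

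When $M$~is incomplete, these subspaces converge to ``walls'' that the developing map cannot reach. This is the phenomenon exploited by Carri\`ere~\cite{Car89}. For him the walls are hyperplanes, and he deduces convexity. Here they have codimension $m \geq 2$, which creates two difficulties.
\begin{itemize}
\item One can go around a wall, so walls whose images cross may lie on different sheets. We replace convexity by a first variation argument. We slide a whole path joining two walls along the attached subspaces, and we obtain a sharp inequality between the positions of the walls and the length of the path (Proposition~\ref{main_inequality}).
\item In the curved model, two walls can be parallel on the left or on the right. A Liouville theorem for subharmonic functions lets us propagate one of these two behaviours to the whole manifold.
\end{itemize}
The outcome is an invariant foliation with complete leaves, and we conclude by a volume argument. This last step borrows Fried's half-space argument~\cite{Fri80}, the canonical balls of Kulkarni and Pinkall~\cite{KP94}, and the cohomological use of a parallel volume form by Goldman and Hirsch~\cite{GH84}.

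\subsection{Plan of the paper}

In Section~\ref{sec:slices}, we foliate the universal cover of~$M$ by Euclidean manifolds, called slices. In Section~\ref{sec:sliding}, we explain how to slide subsets of a slice to neighbouring slices. Section~\ref{sec:inequality} contains the key inequality. Section~\ref{sec:single} deals with a degenerate case. In Section~\ref{sec:leaves}, we construct the foliation with complete leaves, and in Section~\ref{sec:conclusion} we prove the Main Theorem.

\section{Slices}
\label{sec:slices}

From now on, we fix $M$ as in the Main Theorem, with fundamental group~$\Gamma$ and developing map $\dev \colon \Mt \to \model$. According to the model, the holonomy has the form
\[\dev(\gamma x) = \rho(\gamma) \dev(x) j(\gamma)^{-1}
\quad\text{or}\quad
\dev(\gamma x) = \Ad \rho(\gamma) \dev(x) + u(\gamma).\]

\subsection{The basic estimate}

We identify each tangent space~$T_x \Mt$ with~$\g$, by letting $X$ correspond to the velocity of $s \mapsto e^{sX} \cdot \dev(x)$. Then $\gamma \in \Gamma$ acts on tangent vectors by~$\Ad \rho(\gamma)$. Since $\Hyp^n$~is contractible, there is a smooth $\rho$-equivariant map
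\[p = (\eta, h) \colon \Mt \to \Hyp^n = \R^m \times \R_{>0}.\]
We endow $T_x \Mt$ with the norm~$\|\cdot\|_{p(x)}$.

\begin{lemma}
\label{basic_estimate}
This Riemannian metric on~$\Mt$ is complete. Along a path with velocity~$X$, we have
\[\|X\|_p \asymp \frac{|X(\eta)|}{h} + |X'(\eta)| + h|X''|
\qquad\text{and}\qquad
|\dot{\eta}| + |\dot{h}| \lesssim h \|X\|_p,\]
where $X'$ and~$X''$ are the derivatives of the vector field~$X$.
\end{lemma}
\begin{proof}
The metric is $\Gamma$-invariant and $M$~is compact. So the metric is complete and $p$~is Lipschitz, which is the second estimate. The first one holds at~$(0,1)$ by equivalence of norms; we transport it by the similarity $w \mapsto \eta + hw$.
\end{proof}

\begin{remark}
We may compose $\dev$ with a transformation of the model, and $p$ with the corresponding element of~$G$. This does not affect the constants in Lemma~\ref{basic_estimate}. We call it a change of \emph{normalization}. In particular, we may apply a similarity to~$(\eta, h)$, or send any given point of~$\Sph^m$ to~$\infty$.
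\end{remark}

\subsection{Slices and their boundaries}

\begin{definition}
A \emph{slice} is a leaf~$S$ of the foliation of~$\Mt$ tangent to the constant vector fields $\R^m \subset \g$. On~$S$ we may write
\[\dev(x) = \tau_{\zeta(x)} \cdy_0\]
for some \emph{base} $y_0 \in \model$ and some local diffeomorphism $\zeta \colon S \to \R^m$. Changing the base adds a constant to~$\zeta$. We introduce:
\begin{itemize}
\item the function $\xi := \eta - \kappa \zeta$;
\item the path distance~$d$ on~$S$ pulled back from~$\R^m$ by~$\zeta$;
\item the completion~$\Sb$ of~$(S, d)$, and the \emph{boundary} $\partial S := \Sb \setminus S$;
\item the function $\delta(x) := d(x, \partial S) \in (0, \infty]$.
\end{itemize}
\end{definition}
Lengths in a slice will always refer to~$d$.

\begin{lemma}
\label{lipschitz}
The functions $\eta$, $\xi$ and~$h$ are Lipschitz on~$(S, d)$, with a constant independent of~$S$ and of the normalization. Their extensions to~$\Sb$ satisfy $\partial S = \{h = 0\}$. In particular $h \lesssim \delta$.
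\end{lemma}
\begin{proof}
A constant field~$b$ has norm $\asymp |b|/h$, so the first claim follows from Lemma~\ref{basic_estimate}. A $d$-Cauchy sequence along which $h$ has a positive limit is also Cauchy for the Riemannian metric induced on~$S$ by~$\Mt$. A leaf of a foliation of a complete manifold is complete, so this sequence converges in~$S$.
\end{proof}

\begin{remark}
\label{inversion}
When $\kappa = 1$, the map $x \mapsto \dev(x)^{-1}$ defines another structure on~$M$, which is complete if and only if the first one is. We equip it with the map $x \mapsto \dev(x)^{-1} p(x)$. Let $S$ be a slice; by a right translation, we may assume that $y_0 = \Id$. Then $S$ is also a slice of the inverted structure, and $(\zeta, \eta, \xi)$ gets replaced by $(-\zeta, \xi, \eta)$.
\end{remark}

We say that an open convex set $C \subset \R^m$ containing~$\zeta(x)$ \emph{lifts at~$x$} if $\zeta$ has a continuous section over~$C$ that passes through~$x$. Two such sections that agree at one point agree wherever both are defined. By uniqueness of path lifting, we have the following principle:
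\begin{itemize}
\item[$(\star)$] \emph{If $C$ lifts at~$x$, then a path from~$x$ to~$\partial S$ cannot have its whole $\zeta$-image, endpoint included, inside~$C$.}
\end{itemize}
The number~$\delta(x)$ is the radius of the largest open ball centred at~$\zeta(x)$ that lifts at~$x$. In particular $\delta$~is lower semicontinuous on~$\Mt$.

\begin{definition}
Suppose that $\delta(x) < \infty$. We call this ball \emph{the ball of~$x$}. Its lift extends to a map from the closed ball to~$\Sb$. The points of~$\partial S$ in the image of this map are the \emph{contact points} of~$x$.
\end{definition}
There is at least one contact point, since otherwise a larger ball would lift.

\subsection{Straightening paths}

Boundary points need not be joined by segments, and $\Sb$ need not be locally compact. The following lemma will be our substitute. We define the \emph{defect} of a path~$\alpha$ from $z$ to~$z'$ by
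\[\defi(\alpha) := \operatorname{length}(\alpha) - |\zeta(z') - \zeta(z)|.\]
A \emph{bridge} is a Lipschitz path with endpoints in~$\partial S$ and interior in~$S$.

\begin{lemma}
\label{straightening}
Let $z, z' \in \partial S$ and $\eps > 0$. Then $z$ and~$z'$ are joined by a finite chain of bridges, of total length at most $d(z, z') + \eps$ and of total defect at most~$\eps$.
\end{lemma}
\begin{proof}
Join $z$ and~$z'$ to points $x, x' \in S$ by very short paths. For small $r > 0$, let $L_r$ be the infimum of the lengths of paths from $x$ to~$x'$ in $\{\delta \geq r\}$. It decreases to~$d(x, x')$ as $r \to 0$. This infimum is attained: the $\zeta$-images of a minimizing sequence subconverge uniformly, and so do the paths themselves, because balls of radius~$r$ lift along them. Let $\alpha$ be a minimizer, with unit speed. It is straight wherever $\delta > r$.

An arc of~$\alpha$ of length at most~$r/2$ can be replaced by its chord without leaving $\{\delta \geq r/2\}$. So any family of such arcs with disjoint interiors has total defect at most $L_r - L_{r/2}$.

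Fix a large number~$K$. Set $t_0 := 0$, and let $t_{i+1}$ be the first time $t \geq t_i + Kr$ such that $\delta(\alpha(t)) = r$, or the final time if there is none. This cuts $\alpha$ into at most $L_r/(Kr) + 1$ pieces. Each piece is straight apart from an initial arc of length at most~$Kr$, so its defect is at most~$2Kr$.

By compactness, there is a number $\theta = \theta(K) > 0$ with the following property: if a curve in~$\R^m$ has length at most~$K^2$ and defect greater than~$1$, then it has an arc of length at most~$\frac{1}{2}$ and defect greater than~$\theta$. We now sort the pieces into three classes.
\begin{itemize}
\item The pieces longer than~$K^2 r$ have total defect at most~$2L_r/K$.
\item The pieces with defect at most~$r$ have total defect at most $L_r/K + r$.
\item Each remaining piece contains an arc of length at most~$r/2$ and defect greater than~$\theta r$. So these pieces have total defect at most $2K(L_r - L_{r/2})/\theta$.
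\end{itemize}
Finally, at every interior cutting point we insert a round trip along a radius to a contact point. This turns the path into a chain of bridges, and adds at most $4L_r/K$ to the total length and defect. We conclude by choosing first $K$~large, then $r$~small.
\end{proof}

\section{Sliding}
\label{sec:sliding}

The goal of this section is to transport subsets of a slice for a time that does not depend on how close they are to the boundary. Throughout, $S$~is a slice with base~$y_0$, and $X \in \g$ satisfies $\|X\| \leq 1$.

\begin{proposition}
\label{sliding}
For every $R \geq 1$, there is a constant $s_{\ref{sliding}}(R) > 0$ such that the following holds. Let $Q$ be a compact interval or Euclidean ball. Let $\alpha \colon Q \to \Sb$ be a $1$-Lipschitz map that sends the interior of~$Q$ into~$S$, with $|\xi| \leq R$ and $h \leq R$ on its image. Then for $|s| \leq s_{\ref{sliding}}(R)$, there are a slice~$S_s$ with base $e^{sX} \cdot y_0$ and a Lipschitz map $\alpha_s \colon Q \to \Sb_s$, with $\alpha_0 = \alpha$, such that:
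\begin{hypothenum}
\item The maps $\zeta \circ \alpha_s - \zeta \circ \alpha$ and $\xi \circ \alpha_s - \xi \circ \alpha$ are~$O_R(|s|)$, and so is the Lipschitz constant of the first one.
\item If $\alpha(t) \in S$, then $s \mapsto \alpha_s(t)$ is a path in~$\Mt$ that depends only on the point~$\alpha(t)$.
\item If $z = \alpha(t) \in \partial S$, then $z_s := \alpha_s(t)$ lies in~$\partial S_s$, and
\[\eta(z_s) = \eta(z), \qquad \zeta(z_s) = \zeta(z) + \xi(z) - e^{sX} \cdot \xi(z).\]
\end{hypothenum}
\end{proposition}
\begin{proof}
For $(x, \zeta) \in \Mt \times \R^m$, write $\xi = \eta(x) - \kappa\zeta$. Consider the differential equation
\[\dot{\zeta} = -X(\xi), \qquad \dot{x} = Y, \quad\text{where } Y(w) := X(w - \kappa\zeta) - X(\xi).\]
It preserves the relation $\dev(x) = \tau_\zeta \cdot e^{sX} \cdot y_0$. The point is that $Y$~vanishes at~$\eta(x)$. So by Lemma~\ref{basic_estimate}, as long as $|\xi| \leq 2R$ and $h \leq 2R$, we have
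\[\|Y\|_p \lesssim_R 1, \qquad |\dot{\eta}| + |\dot{h}| \lesssim_R h, \qquad |\dot{\zeta}| + |\dot{\xi}| \lesssim_R 1.\]
Since $\Mt$ is complete, the solution starting from $(\alpha(t), \zeta(\alpha(t)))$ exists and satisfies these bounds for a time that depends only on~$R$. This defines $\alpha_s(t)$ whenever $\alpha(t) \in S$.

For fixed~$s$, these points lie in a single slice~$S_s$. By Lemma~\ref{lipschitz}, we then have $|\partial_t \xi| \lesssim |\partial_t \zeta|$, hence $|\partial_s \partial_t \zeta| \lesssim_R |\partial_t \zeta|$. Gronwall's lemma gives~(i). In particular $\alpha_s$~is Lipschitz, and extends to~$Q$.

Now let $\alpha(t)$ tend to $z \in \partial S$. Then $h$, hence also~$\dot{\eta}$, tends to~$0$ along the whole solution. So $z_s \in \partial S_s$ and $\eta(z_s)$ is constant. In the limit we get $\dot{\zeta} = -X(\xi)$ and $\dot{\xi} = \kappa X(\xi)$, which gives~(iii).
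\end{proof}

\begin{corollary}
\label{sliding_balls}
For every $R \geq 1$, there is a constant $s_{\ref{sliding_balls}}(R) > 0$ such that the following holds. Let $x \in S$ satisfy $R^{-1} \leq \delta(x) \leq R$ and $|\xi(x)| \leq R$. Then for $|s| \leq s_{\ref{sliding_balls}}(R)$, the path $\tau_{\zeta(x)} \cdot e^{sX} \cdot y_0$ lifts to a path $x_s \in S_s$ with $x_0 = x$, along which $\delta$ and~$\xi$ vary by~$O_R(|s|)$. Moreover, let $z$ be a contact point of~$x$, and let $u$ be the unit vector pointing from~$\zeta(x)$ to~$\zeta(z)$. Then:
\begin{hypothenum}
\item There is a path $\beta \colon [0, \delta(x)] \to \Sb_s$ from~$x_s$ to~$z_s$ with $(\zeta \circ \beta)' = u + O_R(|s|)$.
\item The number $v := |\zeta(z_s) - \zeta(x)| - \delta(x_s)$ is nonnegative. If $v = 0$, then $z_s$ is a contact point of~$x_s$.
\item Every contact point~$z'$ of~$x_s$ satisfies $d(z', z_s) \leq |\zeta(z') - \zeta(z_s)| + 4v$.
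\end{hypothenum}
\end{corollary}
\begin{proof}
Slide the closed ball of~$x$. The map $\zeta \circ \alpha_s$ differs from the identity by a map whose size and Lipschitz constant are~$O_R(|s|)$. So it is injective, and its image contains a ball of radius $\delta(x) - O_R(|s|)$ centred at~$\zeta(x)$. Let $t_s$ be the preimage of~$\zeta(x)$, and set $x_s := \alpha_s(t_s)$. Then $\delta(x_s) \geq \delta(x) - O_R(|s|)$.

Let $\beta$ be the image by~$\alpha_s$ of the segment from~$t_s$ to~$\zeta(z)$; it satisfies~(i). For small~$s$, the function $|\zeta - \zeta(x)|$ increases along~$\beta$, at least half as fast as the arc length. Now $(\star)$ gives~(ii), and with it the upper bound on~$\delta(x_s)$. The path~$\beta$ stays in the ball of~$x_s$ except for a final arc of length at most~$2v$. Joining $z'$ to the start of this arc by a chord, we get~(iii).
\end{proof}

We will often apply this corollary \emph{backwards}, that is, to the point~$x_s$ and the time~$-s$.

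\section{The main inequality}
\label{sec:inequality}

Given two points $z, z' \in \Sb$, we write $\Delta\xi := \xi(z') - \xi(z)$, and similarly for $\eta$ and~$\zeta$.

\begin{proposition}
\label{main_inequality}
For every slice~$S$ and all $z, z' \in \partial S$, we have
\[|\Delta\xi| + |\Delta\eta| \leq \kappa\, d(z, z').\]
\end{proposition}
\begin{proof}
Let $\lambda$ be the supremum of $(|\Delta\xi| + |\Delta\eta|)/d(z, z')$ over all slices and all pairs of distinct boundary points. It is finite by Lemma~\ref{lipschitz}, and unchanged when we renormalize by a similarity. Suppose that $\lambda > \kappa$.

Take a pair at distance~$1$ whose ratio exceeds $\lambda - \eps$, and apply Lemma~\ref{straightening}. To each bridge~$\alpha$ of the chain, attach the number
\[\big( \lambda \operatorname{length}(\alpha) - |\Delta\xi| - |\Delta\eta| \big) + \defi(\alpha),\]
where $\Delta$ refers to the endpoints of~$\alpha$. Both terms are nonnegative. These numbers add up to at most $(\lambda + 2)\eps$, while the lengths add up to at least~$1$. Selecting one bridge, rescaling it and letting $\eps \to 0$, we obtain a sequence of bridges of length~$1$ along which
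\[\defi(\alpha) \to 0, \qquad \Delta\zeta \to u, \qquad \Delta\xi \to a, \qquad \Delta\eta \to b,\]
where $|u| = 1$, $b - a = \kappa u$ and $|a| + |b| = \lambda$. Since $\lambda > \kappa$, we have $a \neq 0$.

Choose $A \in \co(m)$ with $\|A\| \leq 1$ and $Aa = cu$ for some $c > 0$. Normalize each bridge so that $\zeta = \eta = 0$ at its initial point; then $\xi$ and~$h$ are uniformly bounded on it. Slide it by $X = A$.

Every vector~$v$ satisfies $|v| - \langle u, v \rangle \leq \frac{1}{2}|v - u|^2$, with equality when $|v| = 1$. The equality case shows that $(\zeta \circ \alpha)' \to u$ in~$L^2$. The inequality, together with Proposition~\ref{sliding}~(i), then gives
\[\limsup \defi(\alpha_s) \leq \limsup \frac{1}{2} \int_0^1 |(\zeta \circ \alpha_s)' - u|^2 \lesssim s^2.\]
On the other hand, by Proposition~\ref{sliding}~(iii), the increments of $\zeta$, $\xi$ and~$\eta$ along~$\alpha_s$ tend respectively to
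\[(1 - cs)u + O(s^2), \qquad a + \kappa c s u + O(s^2), \qquad b.\]
Since $\alpha_s$ is a bridge, the definition of~$\lambda$ yields, for all small $s > 0$,
\[\lambda - \kappa c s \leq \lambda(1 - cs) + O(s^2).\]
This contradicts $\lambda > \kappa$.
\end{proof}

In the flat case, this says that $\xi$~is constant on the boundary of each slice. In the curved case, it has the following consequence.

\begin{corollary}
\label{purity}
Suppose that $\kappa = 1$. If $z$ and~$z'$ are contact points of the same point~$x$, then $\Delta\xi = 0$ or $\Delta\eta = 0$.
\end{corollary}
\begin{proof}
We may assume that $z \neq z'$. Slide the closed ball of~$x$ by some $A \in \co(m)$, and write $\zeta \circ \alpha_s = \Id + e$. Let $\zeta_\theta := (1 - \theta)\zeta(z) + \theta\zeta(z')$, and let $\zeta_{\theta,s}$ be the corresponding point of the segment from $\zeta(z_s)$ to~$\zeta(z'_s)$. With constants depending on the configuration, $\zeta_\theta$ lies at distance $\gtrsim \theta(1 - \theta)$ from the sphere, whereas
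\[|\zeta_{\theta,s} - \zeta_\theta - e(\zeta_\theta)| \lesssim |s|\, \theta(1 - \theta).\]
For small~$s$, the contraction principle shows that the whole segment lies in the image of $\Id + e$. So it lifts to~$\Sb_s$, and $d(z_s, z'_s) = |\zeta(z'_s) - \zeta(z_s)|$. Proposition~\ref{main_inequality} now reads
\[|e^{sA}\Delta\xi| + |\Delta\eta| \leq |\Delta\eta - e^{sA}\Delta\xi|.\]
If both vectors were nonzero, $e^{sA}\Delta\xi$ would be a negative multiple of~$\Delta\eta$ for all~$A$ and all small~$s$. This is impossible since $m \geq 2$.
\end{proof}

\section{Balls with a single contact point}
\label{sec:single}

Corollary~\ref{purity} gives no information when no point has two contact points. In this section, we show that the boundary of a slice is then as simple as possible.

\begin{lemma}
\label{unique_contact}
Let $S$ be a slice in which every point~$x$ has exactly one contact point~$\pi(x)$. Then $\pi$ is continuous, and the half-space that contains the ball of~$x$ and is tangent to it at~$\zeta(\pi(x))$ lifts at~$x$. Moreover, $\zeta \circ \pi$ is locally Lipschitz.
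\end{lemma}
\begin{proof}
If $x_k \to x$, then any limit of the radii from $x_k$ to~$\pi(x_k)$ is a radius along which $\delta$ tends to~$0$, hence is the radius from $x$ to~$\pi(x)$. So $\pi$~is continuous. For $y$ near~$x$ we have $\delta(y) \leq |\zeta(y) - \zeta(\pi(x))|$, with equality at~$x$. It follows that $\delta$~is locally semiconcave and~$C^1$, with
\[|\nabla\delta| = 1 \quad\text{and}\quad \zeta \circ \pi = \zeta - \delta\,\nabla\delta.\]
An integral curve~$y(t)$ of~$\nabla\delta$ starting at~$x$ satisfies $\delta(y(t)) = \delta(x) + t$, so it extends to all $t > 0$. Following it back to~$x$ and then going on to~$\pi(x)$, we get a path of length~$\delta(y(t))$ from $y(t)$ to~$\partial S$. Such a path is a radius. Thus the balls of the points~$y(t)$ increase to the required half-space.

This half-space provides an affine function that bounds $\delta$ from below near~$x$, with equality at~$x$. So $\delta$~is locally convex. Being also semiconcave, it has a locally Lipschitz gradient.
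\end{proof}

\begin{proposition}
\label{single_point}
Suppose that $\kappa = 1$. Suppose also that no point has two contact points, in any normalization of the given structure or of the inverted one. Then the boundary of every slice has at most one point.
\end{proposition}
The idea is that a nearly flat boundary can be bent the wrong way by a quadratic vector field.
\begin{proof}
Let $\partial S \neq \emptyset$. If $x$ tends to a point of~$\partial S$, then $\pi(x)$ tends to the same point. So it suffices to show that $\pi$~is locally constant.

Suppose that $y_k \to y$ in~$S$, with $z_k := \pi(y_k)$ different from $z := \pi(y)$. Let $H_k$ and~$H$ be the half-spaces given by Lemma~\ref{unique_contact}, and $\nu_k \to \nu$ their inward unit normals. For large~$k$ their lifts agree on $H_k \cap H$. Therefore $\zeta(z_k) \neq \zeta(z)$, and by~$(\star)$ we have $\zeta(z) \notin H_k$ and $\zeta(z_k) \notin H$.

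For each~$k$, normalize so that $\zeta(z) = \eta(z) = 0$ and $|\zeta(z_k)| = 1$. Call $\langle \zeta, \nu \rangle$ the \emph{height}; then the height of~$z_k$ tends to~$0$. Passing to a subsequence and inverting the structure if necessary (Remark~\ref{inversion}), we may assume that $|\xi(z_k)| \geq \frac{1}{2}$. In what follows, all constants are independent of~$k$.

Let $x$ be the point of the lift of~$H$ such that $\zeta(x) = \nu$. We have $\delta(x) = 1$ and $\pi(x) = z$. Slide by a field $X = q_c$ with $\|X\| \leq 1$; then $\zeta(z_s) = \xi(z_s) = 0$.
\begin{itemize}
\item We claim that for small~$|s|$, the half-space~$H$ still lifts at~$x_s$. Let $z'$ be the contact point of~$x_s$, and set $\zeta' := \zeta(z')$ and $v := 1 - \delta(x_s) \geq 0$. Corollary~\ref{sliding_balls}~(iii) gives $|\xi(z')| \lesssim |\zeta'| + v$.

Sliding backwards, we get a path from~$x$ to a point of~$\partial S$ located at $\zeta' + O(|s|\,|\xi(z')|^2)$. This path starts at height~$1$, has length close to~$1$ and has nearly constant velocity. So its height either decreases, or stays above~$\frac{1}{2}$. By~$(\star)$ applied to~$H$, its final height cannot be positive. Therefore
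\[\langle \zeta', \nu \rangle \lesssim |s| \left( |\zeta'|^2 + v^2 \right).\]
On the other hand, $|\zeta' - \nu| = 1 - v$ gives $2\langle \zeta', \nu \rangle \geq |\zeta'|^2 + v$. For small~$|s|$, this forces $\zeta' = 0$ and $v = 0$. The claim now follows from Lemma~\ref{unique_contact}.

\item Let $\alpha$ be the path that goes straight from~$x$ to $\zeta(z_k) + \nu_k$ inside~$H$, then straight to~$z_k$ inside~$H_k$. Its length is bounded. Choose $c$ so that $\langle q_c(\xi(z_k)), \nu \rangle$ is less than a fixed negative constant, and slide~$\alpha$.

For $s > 0$ small and then $k$~large, Proposition~\ref{sliding}~(iii) shows that $\alpha_s$ ends at a positive height. It starts in the ball of~$x_s$; its height exceeds~$\frac{1}{2}$ on the first leg, and decreases on the second one. So it reaches~$\partial S_s$ without leaving~$H$, which contradicts~$(\star)$. \qedhere
\end{itemize}
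\end{proof}

\section{A foliation with complete leaves}
\label{sec:leaves}

We will use Palais's theorem~\cite{Pal57}: a finite-dimensional Lie algebra of vector fields that is generated by complete fields integrates to an action of the corresponding simply connected group. In particular, $M$~is complete as soon as a generating family of right-invariant (or of left-invariant, or of constant) fields on~$\model$ pulls back to complete fields on~$\Mt$. Indeed, $\dev$~is then an equivariant local diffeomorphism between homogeneous spaces.

\begin{assumption}
From now on, we assume that $M$~is not complete.
\end{assumption}

The conjugates of~$\R^m$ span~$\g$. So in some normalization, some slice has nonempty boundary.

\begin{definition}
Let $w \in \Sph^m$. Let $P \subset G$ be its stabilizer, which is connected, and $\p$~the Lie algebra of~$P$. We set
\[f(x) := \dev(x)(w),\]
which lies in~$\Sph^m$ if $\kappa = 1$, and in $T_w \Sph^m$ if $\kappa = 0$. The \emph{$w$-leaves} are the connected components of the fibres of~$f$. The $w$-leaf through~$x$ is \emph{complete} if $\dev$ restricts to a covering from this leaf onto $\dev(x)P$, respectively onto $\dev(x) + \p$.
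\end{definition}

\begin{proposition}
\label{complete_leaves}
Possibly after inverting the structure (if $\kappa = 1$), there is a point $w \in \Sph^m$ such that all $w$-leaves are complete.
\end{proposition}

We first explain how to recognize one complete leaf. Let $\delta(x) < \infty$, and take $y_0 = \dev(x)$ as a base, so that $\zeta(x) = 0$. Set $w := \dev(x)^{-1}(0)$ if $\kappa = 1$, and $w := 0$ if $\kappa = 0$. If $X(0) = 0$, then the path~$x_s$ runs along the $w$-leaf of~$x$. If $z \in \partial S$ satisfies $\xi(z) = 0$, then $\xi(z_s) = 0$ and $\zeta(z_s) = \zeta(z)$. So Corollary~\ref{sliding_balls}~(ii), applied forwards and backwards, shows that:
\begin{equation}
\label{eq:stationary}
\text{if both $x$ and $x_s$ have a contact point with $\xi = 0$, then } \delta(x_s) = \delta(x).
\end{equation}
The existence of such a contact point also gives $|\xi(x)| \lesssim \delta(x)$, so the allowed range of~$s$ depends only on~$\delta(x)$. Suppose that this situation reproduces itself after every such step, for all~$X$ with $X(0) = 0$ and $\|X\| \leq 1$ and all~$s$ in a fixed interval. Then we can iterate indefinitely, so the leaf is complete and $\delta$~is constant on it.

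\begin{proof}[Proof of Proposition~\ref{complete_leaves} for $\kappa = 0$]
By Proposition~\ref{main_inequality}, $\xi = \eta$ is constant on the boundary of each slice. Let $U$ be the union of the slices that have nonempty boundary and for which this constant is~$0$. We normalize so that $U \neq \emptyset$. Sliding by a field that vanishes at~$0$ keeps us in~$U$. By the preceding discussion, $U$~is a union of complete $0$-leaves. So $U$ is saturated for two transverse foliations of complementary dimensions. Since $\Mt$~is connected, $U = \Mt$.
\end{proof}

For the rest of this section, we take $\kappa = 1$.

\begin{lemma}
\label{one_leaf}
Possibly after inverting the structure and changing the normalization, there is a point~$w$ and a complete $w$-leaf in $f^{-1}(\R^m)$ on which $\delta$~is constant.
\end{lemma}
\begin{proof}
Under the hypothesis of Proposition~\ref{single_point}, $\xi$~is constant on the boundary of each slice, and we find such a leaf as in the flat case. Otherwise, we may assume that some point~$x$ has two contact points $z_1 \neq z_2$. By Corollary~\ref{purity} and Remark~\ref{inversion}, we may arrange that
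\[\zeta(x) = 0, \qquad \delta(x) = 1, \qquad \xi(z_1) = \xi(z_2) = 0.\]
Set $\zeta_i := \zeta(z_i) = \eta(z_i)$, and let $X(0) = 0$. It is enough to show that $\delta(x_s) = 1$ for all~$s$ in an interval depending only on $|\zeta_1 - \zeta_2|$. Indeed, by Corollary~\ref{sliding_balls}~(ii), the point~$x_s$ then has the same configuration of contact points as~$x$.

Let $v := 1 - \delta(x_s) \geq 0$. Let $z'$ be a contact point of~$x_s$, and set $\zeta' := \zeta(z')$, $\xi' := \xi(z')$ and $a_i := \zeta' - (1 - v)\zeta_i$. Proposition~\ref{main_inequality} and Corollary~\ref{sliding_balls}~(iii) give
\[|\xi'| + |a_i + \xi'| \leq |a_i| + 6v \qquad (i = 1, 2).\]
If some $a_i$ vanishes, then $|\xi'| \leq 3v$. If not, set $u_i := a_i/|a_i|$; we get $|\xi'| + \langle \xi', u_i \rangle \leq 6v$, hence
\[\left( 2 - |u_1 + u_2| \right) |\xi'| \leq 12 v.\]
The points $\zeta'$, $(1 - v)\zeta_1$ and $(1 - v)\zeta_2$ lie on a sphere of radius $1 - v$. By the law of sines, the angle between $u_1$ and~$u_2$ has sine at least $\frac{1}{2}|\zeta_1 - \zeta_2|$. So in both cases $|\xi'| \lesssim v$, with a constant depending only on $|\zeta_1 - \zeta_2|$.

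Finally, we apply Corollary~\ref{sliding_balls}~(ii) backwards to~$z'$. Since $X(0) = 0$, it gives $v \lesssim |s|\,|\xi'| \lesssim |s|\, v$. For small~$|s|$, we conclude that $v = 0$.
\end{proof}

\begin{lemma}
\label{liouville}
Let $L \subset f^{-1}(\R^m)$ be a complete $w$-leaf on which $\delta$ has a positive lower bound. Then $\delta$~is constant on~$L$ (possibly infinite).
\end{lemma}
\begin{proof}
Normalize so that $f = 0$ on~$L$, and at each $x \in L$ use the base~$\dev(x)$. The simply connected group~$C$ with Lie algebra~$\co(m)$ acts on~$L$, lifting left multiplication. Let $(A_i)$ be the basis of~$\co(m)$ formed by $\sqrt{m-1}\,\Id$ and the standard generators of rotations in the coordinate planes. For every $\xi \in \R^m$ and every unit vector~$u$, we have
\begin{equation}
\label{eq:casimir}
\sum_i A_i^2 = 0, \qquad \sum_i |A_i \xi|^2 = 2(m-1)|\xi|^2, \qquad \sum_i \langle A_i \xi, u \rangle^2 \geq |\xi|^2.
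\end{equation}
We endow $C$ with the bi-invariant metric for which this basis is orthonormal.

The function $\phi := \delta^{-2m}$ is bounded on~$L$. It is continuous, by Corollary~\ref{sliding_balls} and lower semicontinuity of~$\delta$. We claim that it is subharmonic along the orbits of~$C$, in the barrier sense of Calabi~\cite{Cal58}. This is clear at points where $\phi = 0$. At any other point~$x$, take a contact point, with coordinates $\xi$, $\eta$ and $\zeta = \eta - \xi = \delta(x)u$. By Corollary~\ref{sliding_balls}~(ii), for small $A \in \co(m)$ we have
\begin{equation}
\label{eq:barrier}
\phi(e^A x) \geq |\eta - e^A \xi|^{-2m},
\end{equation}
with equality at $A = 0$. By~\eqref{eq:casimir}, the Laplacian of the right-hand side at $A = 0$ is
\[2m\, \delta(x)^{-2m-2} \sum_i \Big( (2m+2) \langle A_i \xi, u \rangle^2 - |A_i \xi|^2 \Big) \geq 0,\]
which proves the claim.

Now $C$ is $\R^2$ if $m = 2$, and $\R \times \Spin(m)$ if $m \geq 3$. In both cases, outside a compact set it has a harmonic function that tends to~$+\infty$. Subtracting small multiples of this function, we see that a bounded subharmonic function attains its maximum. By the strong maximum principle, $\phi$~is constant on every orbit of~$C$.

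So the right-hand side of~\eqref{eq:barrier} has a local maximum at $A = 0$, which forces $\xi = 0$. Thus every contact point of every point of~$L$ satisfies $\xi = 0$. If $\delta$ is finite somewhere on~$L$, then \eqref{eq:stationary} shows that it is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{complete_leaves} for $\kappa = 1$]
Take $w$ as in Lemma~\ref{one_leaf}, and let $U$ be the interior of the union of the complete $w$-leaves. The universal cover~$\widetilde{P}$ acts on this union on the right. This action commutes with the local left translations~$\tau_b$, and the slices in~$f^{-1}(\R^m)$ are transverse to the leaves. This has two consequences for a complete leaf $L \subset f^{-1}(\R^m)$:
\begin{itemize}
\item if $\delta \geq r > 0$ on~$L$, then $U$ contains the $r$-neighbourhood of each point of~$L$ in its slice;
\item if $L \subset U$, then $\delta$ has a positive lower bound on~$L$.
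\end{itemize}
So $U$ is nonempty by Lemma~\ref{one_leaf}. By Lemma~\ref{liouville}, whenever $U$ contains a point $x \in f^{-1}(\R^m)$, it contains the $\delta(x)$-neighbourhood of~$x$ in its slice. It follows that $U \cap f^{-1}(\R^m)$ is a union of slices, as well as a union of leaves.

The set $f^{-1}(\R^m)$ is connected, because its complement is a closed submanifold of codimension $m \geq 2$. Hence $U \supset f^{-1}(\R^m)$. Repeating the argument with another point of~$\Sph^m$ sent to~$\infty$, we get $U = \Mt$.
\end{proof}

\section{Proof of the Main Theorem}
\label{sec:conclusion}

Let $w$ be given by Proposition~\ref{complete_leaves}. It is the only point with this property: indeed the stabilizers in~$\g$ of two distinct points span~$\g$, and $M$~is not complete. Hence $w$ is fixed by~$j(\Gamma)$ if $\kappa = 1$, and by~$\rho(\Gamma)$ if $\kappa = 0$. In both cases, $\Gamma$~permutes the $w$-leaves and $f$~is equivariant.

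Both models have an invariant volume form, which descends to~$M$. We now use it to reach a contradiction.

\begin{proof}[Proof of the Main Theorem for $\kappa = 1$]
Let $\sigma$ and~$\sigma'$ be two sections of~$f$ over the same ball of~$\Sph^m$. Their developments differ by a $P$-valued function, which we may lift to~$\widetilde{P}$. So if $\sigma$ and~$\sigma'$ meet the same leaf over one point, they do so over every point. It follows that the space~$\Omega$ of leaves is a connected Hausdorff manifold, that $f$ induces a local homeomorphism $\bar{f} \colon \Omega \to \Sph^m$, and that $\Mt$ covers the fibre product $\Omega \times_{\Sph^m} G$. Since $M$~is not complete, $\bar{f}$~has no global section.

For $\omega \in \Omega$, consider the round open balls containing~$\bar{f}(\omega)$ over which $\bar{f}$ has a section through~$\omega$. Any two of them have connected intersection, so these sections glue together. Hence the complement~$Z(\omega)$ of their union is a nonempty compact set. Send $\bar{f}(\omega)$ to~$\infty$, and let $c(\omega)$ be the centre of the smallest closed Euclidean ball containing~$Z(\omega)$. This defines an equivariant map $c \colon \Omega \to \Sph^m$ with $c(\omega) \neq \bar{f}(\omega)$. It is a Borel map, because $Z$ is upper semicontinuous.

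Let $X_\omega \in \g$ generate the unit speed translation along the geodesic of~$\Hyp^n$ from $c(\omega)$ to~$\bar{f}(\omega)$. Left multiplication by $\exp(sX_\omega)$ preserves the coset $\{g \in G \mid g(w) = \bar{f}(\omega)\}$, so it lifts to a flow on the leaf~$\omega$. The time-one maps of these flows form a Borel bijection~$\Phi$ of~$\Mt$ that commutes with~$\Gamma$.

In a local trivialization of the principal bundle $G \to \Sph^m$, the Haar measure of~$G$ is the product of a measure on the base by the \emph{right} Haar measure of~$P$. On each leaf, $\Phi$~acts as \emph{left} multiplication by a similarity whose ratio is different from~$1$ and independent of the leaf. So $\Phi$ multiplies the volume by a constant different from~$1$. But $\Phi$ induces a bijection of~$M$, whose volume is finite and positive. This is a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem for $\kappa = 0$]
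We have $w = 0$. Let $S$ be a slice with nonempty boundary, with a base chosen so that $\zeta = f$ on~$S$. Translations by~$\p$ act on~$\Mt$ and permute the slices, so that $\Mt \simeq S \times \p$. Thus $\Gamma$ acts on $S \simeq \Mt/\p$ by similarities, and the translates of some compact set cover~$S$.
\begin{itemize}
\item Following Fried~\cite{Fri80}, let us show that each $x \in S$ has only one contact point. Let $B$ be the ball of~$x$, let $z$ be a contact point, and let $x_k \to z$ along the radius. After passing to a subsequence, there are elements $\gamma_k \in \Gamma$ such that $\gamma_k x_k$ converges to some $y \in S$, and such that the image of the direction of the radius converges too.

Since $\delta(x_k) \to 0$, the ratio of~$\gamma_k$ tends to infinity. So the balls $\gamma_k B$ converge to a half-space~$H$ that lifts at~$y$, and whose boundary is at distance~$\delta(y)$ from~$\zeta(y)$. For large~$k$, the half-space $\gamma_k^{-1} H$ lifts at~$x_k$. Its boundary passes within $2\delta(x_k)$ of~$\zeta(x_k)$, and its normal tends to the direction of the radius. Passing to the limit, the half-space tangent to~$B$ at~$\zeta(z)$ lifts at~$x$. By~$(\star)$, there is no other contact point.

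\item By Lemma~\ref{unique_contact}, we now have a locally Lipschitz equivariant map $\zeta \circ \pi \colon S \to \R^m$. It is constant along radii, so its differential has rank less than~$m$ almost everywhere. Let $\psi \colon \Mt \to \R^m$ be its pullback.

For each~$x$, the set $\{Y \in \g \mid Y(0) = \psi(x)\}$ is an affine subspace. So a partition of unity provides a locally Lipschitz equivariant map $\sigma \colon \Mt \to \g$ with $\sigma(x)(0) = \psi(x)$. Its Jacobian vanishes almost everywhere. The maps $\dev$ and~$\sigma$ are equivariantly homotopic by linear interpolation, so Stokes's theorem gives
\[0 \neq \int_M \dev^* \mathrm{vol} = \int_M \sigma^* \mathrm{vol} = 0.\]
This contradiction completes the proof. \qedhere
\end{itemize}
\end{proof}

\end{document}
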